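\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\tH}{\widetilde H}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{Viro}{Viro's Theorem}
\newtheorem*{Problem}{Convexity Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The convexity problem in patchworking]{Tropical Localization, Torsion,
and the Convexity Problem in Viro's Patchworking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the convexity hypothesis cannot be removed from Viro's
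combinatorial patchworking theorem. In every sufficiently large dimension and
every degree $d\geq 3$, some unimodular triangulation yields a hypersurface
which is not homotopy equivalent to any nonsingular real algebraic hypersurface
of degree $d$. A variant of tropical localization shows that every patchworked
hypersurface is nevertheless the real locus of a symplectic hypersurface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first part of Hilbert's sixteenth problem asks which topological types occur
among nonsingular real hypersurfaces of a given degree. Many of the known
examples, including the counterexamples to Ragsdale's conjecture \cite{IV}, come
from Viro's method of patchworking. In its combinatorial form, the method starts
from a lattice triangulation of the simplex
\[ \Delta^n_d=\{p\in\bR^{n+1}_{\geq0} : p_0+\dots+p_n=d\} \]
and a sign $\epsilon_\alpha$ at each vertex $\alpha$. By a rule recalled in
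Section \ref{sec:T}, these data determine a piecewise linear hypersurface in
$\bR\bP^n$, called a \emph{T-hypersurface of degree $d$}. The triangulation and
the hypersurface are \emph{primitive} if all simplices are unimodular. The
triangulation is \emph{convex} if its maximal simplices are the domains of
linearity of a convex function $\nu$.

\begin{Viro}[\cite{viro}; see also {\cite[Chapter 11]{GKZ}}]
If the triangulation is convex and $t>0$ is small, then
$\sum_\alpha\epsilon_\alpha t^{\nu(\alpha)}x^\alpha=0$ defines a nonsingular
hypersurface in $\bR\bP^n$ which is isotopic to the T-hypersurface.
\end{Viro}

The function $\nu$ is needed to write down the polynomial, but it plays no part
in the definition of the T-hypersurface. This leads to a question which dates
back at least to the 1990s; see De Loera and Wicklin \cite{DW}.

\begin{Problem}
Is every T-hypersurface of degree $d$ isotopic to a nonsingular real algebraic
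hypersurface of degree $d$?
\end{Problem}

The difficulty is that T-hypersurfaces pass the usual tests. Itenberg and
Shustin showed that T-curves are realized by real pseudo-holomorphic curves
\cite{IS1}, and that T-hypersurfaces satisfy classical congruences and
inequalities of real algebraic geometry \cite{IS2}. In the primitive case,
Renaudineau and Shaw \cite{RS} bounded the Betti numbers by Hodge numbers, and
Brugall\'e, L\'opez de Medrano and Rau \cite{BLR} proved that these bounds do
not require convexity.

The closest negative results known to us concern other objects. Bertrand and
Brugall\'e \cite{BB} used a more general form of patchworking to produce curves
in ruled surfaces whose position relative to the ruling is not algebraic.
Celaya, Loho and Yuen \cite{CLY} obtained oriented matroids, including a
non-realizable one, from triangulations of products of simplices.

Theorem \ref{symplectic} draws on Abouzaid's work on mirror symmetry for toric varieties
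\cite{A1,A2}. Building on Mikhalkin \cite{mikhalkin}, he replaces a complex
hypersurface by its \emph{tropical localization}, a symplectic hypersurface
whose equation involves, near each point, only the monomials of one cell. His
cohomology groups then become simplicial cohomology groups relative to a
subcomplex selected by signs. We use the first step in a setting where there is no
convex function. Localization still gives a symplectic hypersurface. A
subcomplex selected by signs also appears in our counting argument, where it
can be far more complicated than algebraic
geometry allows.

\subsubsection*{Statement of results}
By an \emph{algebraic hypersurface} we mean the zero set in $\bR\bP^n$ of a real
form with no real singular point. We answer the Convexity Problem in the
negative.

\begin{thm}\label{main}
There is an integer $n_0$ with the following property. For every $n\geq n_0$ and
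every $d\geq3$, there is a primitive T-hypersurface of degree $d$ in $\bR\bP^n$
whose integral homology is not isomorphic to that of any algebraic hypersurface
of degree $d$ in $\bR\bP^n$.
\end{thm}

The proof compares two estimates.

\begin{thm}\label{lower}
For all sufficiently large $n$ and all $d\geq3$, the integral homology of
primitive T-hypersurfaces of degree $d$ in $\bR\bP^n$ takes at least $2^{E}$
distinct values, where
\[ E=\max\bigl(2^{n/14},(d/7)^n\bigr). \]
\end{thm}

\begin{thm}\label{upper}
For all $n,d\geq1$, the space of real forms of degree $d$ in $n+1$ variables
with no singular point in $\bR\bP^n$ has at most
\[ \bigl(2^{3n+9}\,n!\bigr)^{N},\qquad N=\binom{n+d}{n}, \]
connected components.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The topological type of an algebraic hypersurface is constant on each component
in Theorem \ref{upper}. For large $n$ we have $2^{3n+9}n!\leq2^{n^2}$, so it is
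enough to check that $n^2N<E$. If $d\leq30$, then $n^2N$ is bounded by a
polynomial in $n$, and is eventually smaller than $2^{n/14}$. If $d>30$ and
$n\geq100$, then $N\leq(e(1+d/n))^n\leq(d/8)^n$, and $n^2<(8/7)^n$.
\end{proof}

Symplectic geometry, by contrast, imposes no restriction at all. Equip
$\bC\bP^n$ with the Fubini--Study form.

\begin{thm}\label{symplectic}
Every T-hypersurface of degree $d$ in $\bR\bP^n$ is isotopic, through
homeomorphisms of $\bR\bP^n$, to the real locus of a smooth symplectic
submanifold of $\bC\bP^n$ which is invariant under conjugation and is the
transverse zero set of a smooth section of $\cO(d)$.
\end{thm}

\begin{cor}
For $n\geq n_0$ and $d\geq3$, there is a real symplectic hypersurface of degree
$d$ in $\bC\bP^n$ which is not equivariantly homeomorphic to any smooth
hypersurface of degree $d$ defined over $\bR$. \qed
\end{cor}

\begin{rem}
Our examples are found by counting, and the dimension $n_0$ is large; we have
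not tried to optimize it. The argument says nothing about the Convexity Problem
for curves or surfaces.
\end{rem}

Counting as a way to prove non-realizability is familiar from the work of
Goodman and Pollack \cite{GP} and of Kalai \cite{kalai} on polytopes and
spheres. Santos \cite{santos} applied it to non-convex triangulations of
products of simplices. Here the triangulation cannot be recovered from the
hypersurface, so our task is to store enough information in a topological
invariant.

On the algebraic side, Orevkov and Kharlamov \cite{OK} proved that the logarithm
of the number of isotopy classes of plane curves has order $d^2$. For components
of the space of forms, the standard estimate by the degree of the discriminant
gives $O(d^n\log d)$. Theorem \ref{upper} removes the factor $\log d$, and this
is what allows us to treat all degrees in a fixed dimension.

\section{Outline and discussion of the argument}

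The argument has five steps.
\begin{enumerate}
\item Localize the equation of a T-hypersurface, using barycentric coordinates
in place of a convex function. Then show that relative homology classes of the
positive subcomplex contribute odd torsion to the hypersurface (Section
\ref{sec:local}).
\item Associate to \emph{every} simplicial complex $K$ on about $n/6$ vertices a
primitive triangulation $\cT_K$ of $\Delta^n_3$, whose positive subcomplex has
the homology of $K$ up to a shift (Section \ref{sec:framework}).
\item Fill a large simplex with copies of $\Delta^n_3$, and choose $K$
independently in each copy. Every copy records one prime number with about
$2^{n/13}$ binary digits (Section \ref{sec:alcove}).
\item When $d$ is very large, an unordered list of primes of this size carries
too little information. Replace the copies of $\Delta^n_3$ by long columns, along
which $K$ varies. Every column records one prime with about $d/5$ binary digits
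(Section \ref{sec:column}).
\item Bound the number of algebraic hypersurfaces (Section \ref{sec:algebraic}).
\end{enumerate}

The reason for the discrepancy is that $\Delta^n_d$ contains $d^n$ unimodular
simplices but, for large $d$, only about $d^n/n!$ lattice points. Steps (2)--(4)
store an amount of information comparable to the first number, up to a factor
exponential in $n$. Step (5) shows that the information carried by an algebraic
hypersurface is governed by the second.

Two extension lemmas for triangulations are proved in Appendix
\ref{app:extend}. The complexes $K$ that we need are constructed in Appendix
\ref{app:torsion}.

\section{The localized hypersurface of a triangulation}\label{sec:local}

\subsection{T-hypersurfaces}\label{sec:T}
All our triangulations have lattice points as vertices. A lattice simplex is
\emph{unimodular} if its edges generate the group of all integer vectors
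parallel to it. Homology has integer coefficients unless others are indicated.

Fix a triangulation $\cT$ of $\Delta=\Delta^n_d$ and signs $\epsilon_\alpha$ at
its vertices. Reflection in the coordinate hyperplanes extends $\cT$ to the
sphere
\[ \Sigma=\{p\in\bR^{n+1}:|p_0|+\dots+|p_n|=d\}. \]
For $s\in\{\pm1\}^{n+1}$, give the vertex $(s_0\alpha_0,\dots,s_n\alpha_n)$ the
sign $\epsilon_\alpha\prod s_j^{\alpha_j}$. Let $h\colon\Sigma\to[-1,1]$ be the
function which is linear on simplices and takes these values at the vertices. It
satisfies $h(-p)=(-1)^dh(p)$.

\begin{defin}
The {\bf T-hypersurface} of $(\cT,\epsilon)$ is the image $X$ of
$\widetilde X=h^{-1}(0)$ in $\Sigma/\{\pm1\}=\bR\bP^n$.
\end{defin}

The sets $\Sigma_\pm=h^{-1}(\pm1)$ are the full subcomplexes on the positive and
on the negative vertices. Every other point is uniquely of the form
\begin{equation}\label{eq:segment}
(1-t)p_-+tp_+,\qquad 0<t<1,
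\end{equation}
where $p_\pm\in\Sigma_\pm$ lie in a common simplex, and there $h=2t-1$. Hence
the complement of $\Sigma_+\cup\Sigma_-$ is a product
$\widetilde X\times(0,1)$. In particular, $\{\pm h\geq0\}$ deformation retracts
onto $\Sigma_\pm$.

\subsection{Tropical localization without convexity}
For a vertex $\alpha$ of $\cT$, let $\psi_\alpha\colon\Delta\to[0,1]$ be the
function which is linear on simplices, equal to $1$ at $\alpha$, and equal to
$0$ at the other vertices. Choose a smooth probability density $\kappa$ with
compact support in the interior of $\Delta$, and set
\[ \phi_\alpha(p)=\int\psi_\alpha(p')\,\kappa(q)\,dq,
\qquad p'=(1-\eta)p+\eta q. \]
Taking $p'$ as the variable of integration shows that $\phi_\alpha$ is smooth up
to the boundary. Let $\delta=1/(2n+2)$, and take $\eta>0$ so small that
$|\psi_\alpha(p')-\psi_\alpha(p)|<\delta/4$ for all $\alpha$, $p$ and $q$.

Call $\alpha$ \emph{active} at $p$ if $\phi_\alpha(p)\geq\delta$. In that case
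$\psi_\alpha>\delta/2$ at $p$ and at all the points $p'$. Thus the active
vertices are vertices of every simplex which contains one of the points $p'$. If
$\alpha,\beta,\gamma$ are active at $p$, it follows that
\begin{equation}\label{eq:exact}
d\phi_\beta(\alpha-\gamma)
=(1-\eta)\bigl(\psi_\beta(\alpha)-\psi_\beta(\gamma)\bigr)
\end{equation}
in a neighbourhood of $p$. Since $\max_\alpha\psi_\alpha\geq2\delta$, at every
point some $\phi_\alpha$ is strictly greater than $\delta$.

Regard $\bC\bP^n$ as the quotient of the sphere $\sum|x_j|^2=d$ by the circle,
and write $x_j=\sqrt{p_j}\,e^{i\theta_j}$. Let $\rho$ be a smooth function which
vanishes on $(-\infty,\delta]$ and has positive derivative on
$(\delta,\infty)$.

\begin{defin}
The {\bf localized equation} of $(\cT,\epsilon)$ is
\[ W(x)=\sum_\alpha\epsilon_\alpha\,\rho(\phi_\alpha(p))\,
e^{i\langle\alpha,\theta\rangle}. \]
\end{defin}

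If $\alpha$ is active at $p$ and $\alpha_j>0$, then $p_j>0$. So $W$ is smooth.
It has weight $d$ for the circle action and satisfies
$W(\bar x)=\overline{W(x)}$, so it is a real section of $\cO(d)$. Theorem
\ref{symplectic} follows from the next two lemmas.

\begin{lem}
The section $W$ is transverse to zero, and its zero set is symplectic.
\end{lem}
\begin{proof}
Fix a zero of $W$. Only the vertices which are active there contribute to $W$
nearby; let $\gamma$ be one of them. A local equation for the zero set is
\[ u=\sum_\alpha u_\alpha,\qquad
u_\alpha=\epsilon_\alpha\,\rho(\phi_\alpha)\,
e^{i\langle\alpha-\gamma,\theta\rangle}. \]
On the dense torus the symplectic form is a constant multiple of
$\sum dp_j\wedge d\theta_j$, and
$\partial_\theta u=i\sum u_\alpha(\alpha-\gamma)$. By \eqref{eq:exact},
\[ d\phi_\beta(\partial_\theta u)
=i(1-\eta)\bigl(u_\beta-\psi_\beta(\gamma)u\bigr). \]
Up to a non-zero constant, the Poisson bracket of $u$ and $\bar u$ is therefore
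\[ \partial_\theta u\cdot\partial_p\bar u-\partial_pu\cdot\partial_\theta\bar u
=2i(1-\eta)\Bigl(\sum_\beta\rho(\phi_\beta)\rho'(\phi_\beta)
-\epsilon_\gamma\rho'(\phi_\gamma)\operatorname{Re}u\Bigr). \]
By continuity, this formula for the bracket also holds on the coordinate
hyperplanes. The sum is positive, so
$\{\operatorname{Re}u,\operatorname{Im}u\}\neq0$ wherever $u=0$. This gives both
assertions.
\end{proof}

\begin{lem}
If $\eta$ is small enough, then the real zero set of $W$ is isotopic to $X$.
\end{lem}
\begin{proof}
Identify the real sphere with $\Sigma$ by $x\mapsto(x_j|x_j|)_j$; this is
equivariantly isotopic to radial projection. In each orthant, $W$ becomes
$\sum\pm\rho(\phi_\alpha)$, with the signs of the reflected vertices. So $W$ is
positive on $\Sigma_+$ and negative on $\Sigma_-$. We claim that $W$ has
positive derivative along a segment \eqref{eq:segment} at each of its zeros.

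It is enough to write the proof in one orthant. At a zero $p$ there are active
vertices of both signs, so $t$ and $1-t$ exceed $\delta/2$. The direction of the
segment is
\[ \xi=p_+-p_-=\sum_\beta c_\beta\beta,\qquad
c_\beta=\begin{cases}\psi_\beta(p)/t&\text{if $\beta$ is positive,}\\
-\psi_\beta(p)/(1-t)&\text{if $\beta$ is negative.}\end{cases} \]
Let $\alpha$ be active at $p$, and let $\sigma$ be a maximal simplex containing
a point $p'$. If $\beta$ is not a vertex of $\sigma$, then $\psi_\beta(p')=0$,
and so $c_\beta=O(\eta)$. Hence the derivative of $\psi_\alpha|_\sigma$ in the
direction $\xi$ is $c_\alpha+O(\eta)$, with a constant depending only on $\cT$.
On integrating, we find $d\phi_\alpha(\xi)=c_\alpha+O(\eta)$. Since
$|c_\alpha|>\delta/2$, this number has the sign of $\alpha$ when $\eta$ is
small. The claim follows.

Each segment thus contains exactly one zero. The zero set is the graph of a
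continuous function $\widetilde X\to(0,1)$, and is invariant under the antipodal
map. Sliding along the segments gives the isotopy.
\end{proof}

\subsection{Torsion and the positive subcomplex}
Let $\cP_i(X)$ be the set of odd primes $q$ for which $H_i(X)$ has $q$-torsion.
We call $B=\Sigma_+\cap\Delta$ the \emph{positive subcomplex}. The following
lemma allows us to ignore all the other orthants.

\begin{lem}\label{lem:torsion}
Let $0<i<n-1$.
\begin{enumerate}
\item The set $\cP_i(X)$ has at most $(8d)^n$ elements.
\item Suppose that $B$ is a union of subcomplexes $B_\sigma$, each containing a
contractible subcomplex $B'_\sigma$. Suppose that $B_\sigma\setminus B'_\sigma$
lies in the interior of $\Delta$ and is disjoint from $B_\tau$ for
$\tau\neq\sigma$. If $q$ is an odd prime and some $H_i(B_\sigma)$ has
$q$-torsion, then $q\in\cP_i(X)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U=(\Sigma_+\cup\Sigma_-)/\{\pm1\}$. The Mayer--Vietoris sequence for
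$\{h\geq0\}$ and $\{h\leq0\}$ shows that the inclusions induce an isomorphism
$H_i(\widetilde X)\cong H_i(\Sigma_+)\oplus H_i(\Sigma_-)$. It commutes with the
antipodal map. Inverting $2$ and taking coinvariants, we obtain
\[ H_i(X;\bZ[\tfrac12])\cong H_i(U;\bZ[\tfrac12]). \]

The triangulation $\cT$ has at most $d^n$ maximal simplices, so $U$ has at most
$2\cdot4^nd^n$ cells. The columns of its boundary matrices have length at most
$\sqrt{n+1}$. The order of the torsion subgroup of $H_i(U)$ divides a non-zero
minor, and by Hadamard's inequality it is at most $(n+1)^{4^nd^n}$. It therefore
has at most $4^nd^n\log_2(n+1)\leq(8d)^n$ prime factors. This proves (1).

For (2), let $B'=\bigcup B'_\sigma$. The open simplices of $B\setminus B'$ lie
in the interior of $\Delta$, so they map homeomorphically onto an open subset of
$U$. Collapsing the complement of this subset gives a map $U\to B/B'$. The
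composite
\[ \bigoplus_\sigma H_i(B_\sigma)\to H_i(U)\to H_i(B,B')
=\bigoplus_\sigma H_i(B_\sigma,B'_\sigma) \]
is an isomorphism, because each $B'_\sigma$ is contractible. So
$H_i(B_\sigma)$ is a direct summand of $H_i(U)$.
\end{proof}

\section{General framework: from complexes to triangulations}
\label{sec:framework}

Throughout this section $n\geq50$. Put
\[ m=\lceil(n-2)/6\rceil,\qquad l=n-2-5m, \]
so that $m-5\leq l\leq m$. By a \emph{complex} we mean a family $K$ of subsets
of $\{1,\dots,l\}$ which is closed under taking subsets. We allow the family
with no members, which we denote by $\circ$; its augmented chain complex is
zero.

A triangulation of a polytope $Q$, together with a total order on its vertices,
determines the \emph{staircase triangulation} of $Q\times[0,1]$. One starts with
the graph of the zero function and raises the vertices to height $1$, one at a
time and in order. Over a simplex with vertices $a_0\prec\dots\prec a_r$, this
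sweeps out the simplices
\[ \{(a_0,1),\dots,(a_i,1),(a_i,0),\dots,(a_r,0)\}. \]
They are unimodular if the original simplex is. Our goal is the following
result.

\begin{prop}\label{prop:universal}
There are a set $V$ of lattice points of $\Delta=\Delta^n_3$, a total order
$\prec$ on all the lattice points of $\Delta$, and a primitive triangulation
$\cT_K$ of $\Delta$ for each complex $K$, with the following properties. Write
$A_K$ for the full subcomplex of $\cT_K$ on $V$.
\begin{enumerate}
\item The restriction of $\cT_K$ to $\partial\Delta$ is independent of $K$.
\item If $K\subset K'$ then $A_K\subset A_{K'}$. The complex $A_\circ$ is
contractible, and $A_K\setminus A_\circ$ lies in the interior of $\Delta$. There
are isomorphisms, compatible with inclusions,
\[ \tH_{i+2m+1}(A_K)\cong\tH_i(K). \]
\item If $K\subset K'$, there is a primitive triangulation of
$\Delta\times[0,1]$ which restricts to $\cT_K$ on the bottom, to $\cT_{K'}$ on
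the top, and to the staircase triangulation for $\prec$ on
$\partial\Delta\times[0,1]$. Its full subcomplex $C$ on $V\times\{0,1\}$
satisfies
\[ A_K\times[0,1]\subset C\subset A_{K'}\times[0,1], \]
and deformation retracts vertically onto $A_{K'}\times\{1\}$.
\end{enumerate}
\end{prop}

\subsection{A configuration of cubic monomials}\label{sec:config}
A \emph{long block} is the poset consisting of two chains $a_1<a_2<a_3$ and
$b_1<b_2<b_3$, with the one further relation $a_1<b_3$. A \emph{short block} is
obtained by deleting $b_3$. Let $\Pi$ be the ordinal sum of $l$ long and $m-l$
short blocks, so that every element of a block is smaller than every element of
a later block. Then $|\Pi|=n-2$. The \emph{order polytope} \cite{stanley}
\[ O=\{z\in[0,1]^\Pi: z_a\geq z_b\text{ whenever }a<b\} \]
has as vertices the indicator functions of the order ideals (downward closed
subsets) of $\Pi$.

Suppose that $\Pi$ is partitioned into chains. To each chain
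$\pi_1<\dots<\pi_r$ associate the coordinates
\begin{equation}\label{eq:gaps}
1-z_{\pi_1},\quad z_{\pi_1}-z_{\pi_2},\quad\dots,\quad z_{\pi_r}.
\end{equation}
These are indexed by the initial segments of the chain. At an order ideal, the
coordinate indexed by its intersection with the chain is $1$ and the others are
$0$. Together they embed $O$ in a product of simplices, and identify $\bZ^\Pi$
with the set of all lattice points of an affine subspace. We use two partitions.
\begin{itemize}
\item The first has three chains. They consist, across all blocks, of the
elements $a_2,a_3$, of the elements $b_1,b_2$, and of the elements $a_1,b_3$.
There are $n+1$ coordinates, and we obtain an embedding $O\subset\Delta^n_3$.
\item The second has two chains, consisting of all the $a$'s and of all the
$b$'s. Call their initial segments \emph{rows} and \emph{columns}. An order
ideal becomes an edge of the complete bipartite graph on the rows and columns.
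\end{itemize}
The second partition gives access to two standard facts about products of two
simplices \cite[Section 6.2]{DRS}. The affine dependencies among a set of
vertices form the cycle space of the corresponding graph, a cycle giving the
alternating sum of its edges. Moreover, every affinely independent set of
vertices spans a unimodular simplex.

Given a block, write $(i,k)$ for the ideal consisting of all earlier blocks and
of $a_1,\dots,a_i,b_1,\dots,b_k$. Let $\omega=3$ in a long block and $\omega=2$
in a short one. In every block we select the ideals
\[ f=(2,\omega),\quad f'=(3,1),\quad g=(0,1),\quad g'=(2,0). \]
In the $j$th long block we write $g_j$ for $g$, and we also select
\[ v_j=(1,2),\quad c_j=(1,1),\quad c'_j=(0,2). \]
Let $F$ consist of the empty ideal, which we call $o$, and of all the $f$ and
$f'$. Let $G$ consist of the ideal $\Pi$ and of all the $g$ and $g'$. Thus
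$|F|=|G|=2m+1$. Let $\cA$ be the set of all these ideals together with the
$v_j,c_j,c'_j$, and let $P\subset O$ be its convex hull.

\begin{lem}\label{lem:config}
The barycentre of $F$ lies in the interior of $\Delta^n_3$. The affine
dependencies among the points of $\cA$ have as a basis the formal sums
\[ R_0=\sum_{a\in F}a-\sum_{a\in G}a,\qquad
R_j=v_j+g_j-c_j-c'_j\quad(1\leq j\leq l). \]
\end{lem}
\begin{proof}
Within a long block, $f$ meets the three chains in $\{a_2\}$, $\{b_1,b_2\}$ and
$\{a_1,b_3\}$, while $f'$ meets them in $\{a_2,a_3\}$, $\{b_1\}$ and $\{a_1\}$.
In a short block one omits $b_3$. Taking $o$ into account, we see that every
initial segment of every chain is cut out by an element of $F$. So every
coordinate is positive at the barycentre.

In the bipartite graph, the edges $g,f'$ form a path from row $0$ to row $3$ of
their block, through column $1$. The edges $g',f$ form a path from column $0$ to
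column $\omega$, through row $2$. Row $3$ and column $\omega$ are row $0$ and
column $0$ of the next block. We obtain two disjoint paths running through all
the blocks, which are joined at their ends by the edges $o$ and $\Pi$. Hence
$F\cup G$ is a single cycle, whose edges alternate between $F$ and $G$.

The edges $c'_j,v_j,c_j$ form a path with the same endpoints as $g_j$. It passes
through column $2$ and row $1$ of the $j$th long block, which meet no other edge
of $\cA$. The description of the cycle space follows.
\end{proof}

\subsection{Triangulations as sections}
For $S\subset\{1,\dots,l\}$, the positive and negative parts of the dependency
$R_S=R_0+\sum_{j\in S}R_j$ are supported on
\[ Z_S^+=F\cup\{v_j:j\in S\},\qquad
Z_S^-=\bigl(G\setminus\{g_j:j\in S\}\bigr)\cup\{c_j,c'_j:j\in S\}. \]
We shall make $Z_S^+$ a simplex exactly when $S\in K$. As in the theory of higher
Stasheff--Tamari orders \cite[Section 6.1]{DRS}, it is convenient to view all
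the resulting triangulations as sections of one complex of higher dimension.

Lift $o$ to height $1$ and every other point of $\cA$ to height $0$. Let
$\widehat P\subset P\times[0,1]$ be the convex hull of the lifts. The
dependencies which survive are spanned by $R_1,\dots,R_l$, and these have
disjoint supports. So $\widehat P$ is the join of a simplex and $l$
parallelograms. Cutting each parallelogram along $c_jc'_j$ gives a triangulation
$\widehat\cT$ of $\widehat P$. Its simplices are the subsets of $\cA$ which
contain no pair $\{v_j,g_j\}$.

\begin{lem}\label{lem:section}
Consider the simplices of $\widehat\cT$ which contain no $Z_S^+$ with
$S\notin K$ and no $Z_S^-$ with $S\in K$. They form the graph of a continuous
function $t_K\colon P\to[0,1]$, and hence project to a triangulation of $P$. If
$K\subset K'$, then $t_K\leq t_{K'}$.
\end{lem}
\begin{proof}
Fix $p\in P$, and let $[t_-,t_+]$ be the fibre of $\widehat P$ over $p$. Let
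$\lambda(t)\in\bR^{\cA}$ be the barycentric coordinates of $(p,t)$ in
$\widehat\cT$, so that $\lambda_o(t)=t$. Any two of these vectors differ by a
dependency. Hence $\lambda_{v_j}-\lambda_{g_j}=t-\vartheta_j$ for some constant
$\vartheta_j$. One of these two coordinates vanishes, and so
\begin{equation}\label{eq:path}
\lambda(t)=\text{constant}+tR_0+\sum_j\max(0,t-\vartheta_j)R_j .
\end{equation}
The support of $\lambda(t)$ contains $v_j$ exactly when $t>\vartheta_j$, and
contains $g_j$ exactly when $t<\vartheta_j$. Put
\[ S_<(t)=\{j:\vartheta_j<t\},\qquad S_\leq(t)=\{j:\vartheta_j\leq t\}. \]

If the support contains $F$, we may subtract a small multiple of $R_0$ from
$\lambda(t)$, so $t>t_-$. The converse follows from \eqref{eq:path}. Thus the
support contains some $Z_S^+$ with $S\notin K$ if and only if
\begin{equation}\label{eq:toohigh}
t>t_-\quad\text{and}\quad S_<(t)\notin K .
\end{equation}

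If the support contains $Z_S^-$, we may add a small multiple of $R_S$, so
$t<t_+$. Also $S_\leq(t)\subset S$, because $g_j$ is in the support for
$j\notin S$. Conversely, if $t<t_+$, then the right derivative of $\lambda$ at
$t$ is $R_S$ with $S=S_\leq(t)$. The coordinates indexed by $Z_S^-$ are then
decreasing, so they are positive at $t$. Thus the support contains some $Z_S^-$
with $S\in K$ if and only if
\begin{equation}\label{eq:toolow}
t<t_+\quad\text{and}\quad S_\leq(t)\in K .
\end{equation}

Let $t^*\in[-\infty,\infty]$ be the supremum of the real numbers $t$ with
$S_\leq(t)\in K$. Since $K$ is closed under taking subsets, $S_\leq(t)\in K$
exactly when $t<t^*$, and $S_<(t)\notin K$ exactly when $t>t^*$. So there is
precisely one $t\in[t_-,t_+]$ for which both \eqref{eq:toohigh} and
\eqref{eq:toolow} fail, namely the point closest to $t^*$. It is non-decreasing
in $K$. The resulting function is continuous because its graph is compact.
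\end{proof}

By Lemma \ref{lem:extend}, the polytope $P$ is a cell of a subdivision of
$\Delta^n_3$ whose cells are joins $\tau*Q$ of a simplex $\tau$ and a face $Q$
of $P$. Moreover, $\tau*\sigma$ is unimodular for every simplex $\sigma$ spanned
by vertices of $Q$. We fix this subdivision.

\begin{defin}
The {\bf triangulation $\cT_K$} of $\Delta^n_3$ is obtained by triangulating each
cell $\tau*Q$ as a join, using on $Q$ the triangulation of Lemma
\ref{lem:section}. We set $V=F\cup\{v_1,\dots,v_l\}$.
\end{defin}

\begin{proof}[Proof of Proposition \ref{prop:universal}, parts (1) and (2)]
The sets $Z_S^+$ and $Z_S^-$ have the same barycentre, which is interior to
$\Delta$ by Lemma \ref{lem:config}. A simplex in $\partial\Delta$ therefore
contains neither of them, and (1) follows.

A subset of $V$ contains no pair $\{v_j,g_j\}$ and no $Z_S^-$. Hence the
simplices of $A_\circ$ are the subsets of $V$ which do not contain $F$. They
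form a cone with apex $v_1$. The remaining simplices of $A_K$ are the $Z_S^+$
with $S\in K$, and their relative interiors lie in the interior of $\Delta$. The
chain complex of $(A_K,A_\circ)$ is thus the augmented chain complex of $K$,
shifted by $|F|=2m+1$. This proves (2).
\end{proof}

\subsection{Interpolating between two triangulations}

\begin{proof}[Proof of Proposition \ref{prop:universal}, part (3)]
Extend $\widehat\cT$ to a simplicial complex in $\Delta\times[0,1]$ as follows.
Over a cell $\tau*Q$, take the join of $\tau\times\{0\}$ with the triangulated
face of $\widehat P$ lying over $Q$. All its simplices are unimodular. Indeed,
after $o$ is removed from a simplex of $\widehat\cT$, no dependency is left, so
the remaining vertices span a unimodular simplex at height $0$; and $o$ is at
height $1$.

Extend $t_K$ to $\Delta$ as the barycentric coordinate of $o$ in $\cT_K$. Its
graph is a subcomplex of $\widehat\cT$, and we still have $t_K\leq t_{K'}$. Let
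$\prec$ be any order in which $o$ comes first. Then the graph of $t_K$ is also a
subcomplex of the staircase triangulation over $\cT_K$, with the same simplices.
We triangulate
\begin{itemize}
\item the region $t\leq t_K$ by the staircase over $\cT_K$;
\item the region $t_K\leq t\leq t_{K'}$ by $\widehat\cT$;
\item the region $t\geq t_{K'}$ by the staircase over $\cT_{K'}$.
\end{itemize}
The middle region lies in the support of $\widehat\cT$, whose vertical fibres
are intervals. It is a subcomplex, because an open simplex of $\widehat\cT$ lies
entirely on, above, or below each of the two graphs. The three pieces agree on
their overlaps, so we have a primitive triangulation. Over $\partial\Delta$ we
have $t_K=t_{K'}$ by part (1), which gives the required restriction to the
sides.

A simplex of $\widehat\cT$ with vertices in $V$ contains no $Z_S^-$. By the
proof of Lemma \ref{lem:section}, it lies at the top $t_+$ of the fibres. If it
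belongs to the middle region, it therefore lies on the graph of $t_{K'}$. Since
$t_K=t_{K'}$ on $A_K$, we conclude that
\[ C=\bigl(A_K\times[0,1]\bigr)\cup
\{(p,t):p\in A_{K'},\ t_{K'}(p)\leq t\leq1\}. \]
This set deformation retracts onto $A_{K'}\times\{1\}$ by increasing $t$.
\end{proof}

\section{Counting hypersurfaces: the combinatorial side}

In this section $n$ is sufficiently large, independently of $d$.

\begin{defin}
A pair of integers $(M,r)$ is {\bf realizable} in degree $d$ and dimension $n$
if there is an $i$, with $0<i<n-1$, such that every set of $M$ odd primes less
than $2^r$ is contained in $\cP_i(X)$ for some primitive T-hypersurface
$X\subset\bR\bP^n$ of degree $d$.
\end{defin}

\subsection{One prime for each alcove}\label{sec:alcove}
Put $y_i=p_0+\dots+p_{i-1}$ for $0\leq i\leq n+1$. The hyperplanes
$y_i-y_j\in\bZ$ cut $\Delta^n_k$ into $k^n$ unimodular simplices, called
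\emph{alcoves}. The vertices of an alcove are obtained from one of them by
increasing each of $y_1,\dots,y_n$ by $1$, in some order. So
$y_1+\dots+y_n$ takes each value modulo $n+1$ exactly once on these vertices.

This colouring identifies every alcove $\sigma$ with $\Delta^n_1$, compatibly on
common faces. After multiplication by $3$ we obtain the \emph{folding map}
\[ \Delta^n_{3k}\to\Delta^n_3, \]
which restricts to a lattice isomorphism on each simplex $3\sigma$. When
$3k\leq d$, we regard $\Delta^n_{3k}$ as the subset $p_0\geq d-3k$ of
$\Delta^n_d$.

\begin{prop}\label{prop:alcove}
For $d\geq3$, the pair
$\bigl(\lfloor d/3\rfloor^n,\lceil2^{n/13}\rceil\bigr)$ is realizable.
\end{prop}
\begin{proof}
Let $k=\lfloor d/3\rfloor$, and assign one of the given primes $q_\sigma$ to
each alcove $\sigma$ of $\Delta^n_k$. Let $u=\lfloor l/2\rfloor\geq n/12-4$. For
large $n$, Lemma \ref{lem:cube} gives a complex $K_\sigma$ on at most $l$
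vertices such that $\tH_{u-4}(K_\sigma)$ has $q_\sigma$-torsion.

Triangulate $3\sigma$ by the pullback of $\cT_{K_\sigma}$ under the folding map.
These triangulations fit together by Proposition \ref{prop:universal}(1). By
Lemma \ref{lem:layers}, they extend to a primitive triangulation of
$\Delta^n_d$. Declare a vertex positive if and only if it lies in
$\Delta^n_{3k}$ and folds to a point of $V$.

The positive subcomplex is the union of copies $B_\sigma$ of $A_{K_\sigma}$.
With $B'_\sigma$ the copy of $A_\circ$, Proposition \ref{prop:universal}(2)
shows that Lemma \ref{lem:torsion}(2) applies in degree $i=(u-4)+(2m+1)$. This
degree is positive and less than $n-1=5m+l+1$.
\end{proof}

\subsection{One prime for each column}\label{sec:column}

\begin{prop}\label{prop:column}
For $d\geq30$, the pair
$\bigl(\lfloor d/6\rfloor^{n-1},\lfloor d/5\rfloor\bigr)$ is realizable.
\end{prop}
\begin{proof}
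We apply Section \ref{sec:framework} in dimension $n-1$, and $m$, $l$, $V$ and
$\cT_K$ now refer to that dimension. Put $k=\lfloor d/6\rfloor$,
$r=\lfloor d/5\rfloor$ and $L=2r+3$, so that $3k+L\leq d$. Identify
\[ \Delta^n_d=\{(p,t):p\in\Delta^{n-1}_d,\ 0\leq t\leq p_0\}. \]
For each alcove $\sigma$ of $\Delta^{n-1}_k$, this simplex contains the
\emph{column} $3\sigma\times[0,L]$.

Assign one of the given primes $q_\sigma$ to each column. For large $n$, Lemma
\ref{lem:telescope} applied to $q_\sigma$ gives complexes on at most $l$
vertices,
\[ \circ\subset Y_0\supset D_1\subset Y_1\supset\dots
\supset D_{r+1}\subset Y_{r+1}. \]
Rename them $K_0,\dots,K_L$. Triangulate $3\sigma\times\{t\}$ by the pullback of
$\cT_{K_t}$. Triangulate $3\sigma\times[t-1,t]$ by Proposition
\ref{prop:universal}(3), turned upside down when $t$ is even.

We next fill in the rest of the simplex. By Lemma \ref{lem:layers}, the
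triangulation of $\Delta^{n-1}_{3k}$ at level $L$ extends to a primitive
triangulation of $\Delta^{n-1}_d$. Order its vertices so that the order on each
$3\sigma$ is the pullback of $\prec$; this is done by sorting the vertices of
$\Delta^{n-1}_{3k}$ by their images under the folding map. For $t=1,2,\dots,d$,
raise the vertices with $p_0\geq t$ from height $t-1$ to height $t$. Do so in
the chosen order if $t$ is odd, and in the opposite order if $t$ is even. This
sweeps out a primitive triangulation of $\Delta^n_d$ in which the columns are
subcomplexes. On the sides and the top of each column it agrees with the
triangulation of the previous paragraph, which we may therefore substitute.

Declare a vertex $(p,t)$ positive if and only if it lies in a column and $p$
folds to a point of $V$. Let $B_\sigma$ be the part of the positive subcomplex
in the column over $3\sigma$, and let $B'_\sigma$ be the copy of
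$A_\circ\times[0,L]$. A point of $B_\sigma\setminus B'_\sigma$ lies over the
interior of $3\sigma$. It has $t>0$ because $K_0=\circ$, and it has
$t\leq d-3k<p_0$. So the hypotheses of Lemma \ref{lem:torsion}(2) hold.

Cut $B_\sigma$ at the even levels. The pieces deformation retract onto the
complexes $A_{Y_j}$, and consecutive pieces meet in the complexes $A_{D_j}$.
Since each $D_j$ is connected, Proposition \ref{prop:universal}(2) and the
Mayer--Vietoris sequence give
\[ H_{2m+2}(B_\sigma)\cong\operatorname{coker}
\Bigl(\bigoplus_jH_1(D_j)\to\bigoplus_jH_1(Y_j)\Bigr)\cong\bZ/q_\sigma . \]
As $2m+2<n-1$, the proposition follows.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{lower}]
Put $s=(8d)^n$. Suppose that $(M,r)$ is realizable and that
$M\leq s\leq2^{r/4}$. By Chebyshev's estimate, the number $\varpi$ of odd primes
less than $2^r$ is at least $2^{r/2}$. By Lemma \ref{lem:torsion}(1), each set
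$\cP_i(X)$ contains at most $\binom sM$ subsets of size $M$. The number of
distinct sets $\cP_i(X)$ is therefore at least
\[ \binom{\varpi}{M}\Big/\binom sM\geq(\varpi/s)^M\geq2^{Mr/4}. \]

If $d\leq2^n$, we use Proposition \ref{prop:alcove}. For large $n$ we have
$\log_2s\leq n(n+3)\leq r/4$. Since $\lfloor d/3\rfloor\geq\max(1,d/5)$, we
obtain $Mr/4\geq E$.

If $d>2^n$, we use Proposition \ref{prop:column}. For large $n$ we again have
$n\log_2(8d)\leq r/4$, and
\[ Mr/4\geq(2d/13)^{n-1}\,d/21\geq(d/7)^n=E. \qedhere \]
\end{proof}

\section{Counting hypersurfaces: the algebraic side}\label{sec:algebraic}

To prove Theorem \ref{upper}, we select an extremal form in each component. Such
a form is pinned down by finitely many points of the sphere; compare Raffalli's
study of forms at maximal distance from the discriminant \cite{raffalli}. The
saving over the usual estimate comes from the fact that these points are
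unordered, much as in Warren's bound on sign patterns \cite{warren}.

Identify the space of forms of degree $d$ with Euclidean space $\bR^N$. Let
\[ R(f,x)=|\nabla f(x)|^2,\qquad x\in\bR^{n+1}, \]
and let $\nabla_fR(f,x)\in\bR^N$ be the gradient of $R$ with respect to $f$. By
Euler's identity, $f$ has no real singular point if and only if $R(f,\cdot)>0$
on the unit sphere $S^n$.

Choose $f_0\in\bR^N$ and a polynomial $g$ on $\bR^{n+1}$, of degree at most
$4d$, which is positive on $S^n$. For $0\leq k\leq N$, consider the following
system in the unknowns $f\in\bR^N$, $\lambda_i,\mu_i\in\bR$ and
$x_i\in\bR^{n+1}$, where $1\leq i\leq k$:
\begin{equation}\label{eq:system}
\begin{gathered}
|x_i|^2=1,\qquad R(f,x_i)=g(x_i),\qquad
\nabla_xR(f,x_i)-\nabla g(x_i)=\mu_ix_i,\\
f-\sum_i\lambda_i\nabla_fR(f,x_i)=f_0 .
\end{gathered}
\end{equation}
It has $N+(n+3)k$ equations and as many unknowns. Call a solution
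\emph{independent} if the $k$ vectors $\nabla_fR(f,x_i)$ are linearly
independent.

\begin{lem}\label{lem:extremal}
Every component of the space of forms with no real singular point contains a
form $f$ which is part of an independent solution, for some $k\leq N$.
\end{lem}
\begin{proof}
Consider the forms in the given component with $R(f,\cdot)\geq g$ on $S^n$. They
form a closed subset of $\bR^N$, which is non-empty because forms can be
rescaled. Let $f$ be a point of this subset nearest to $f_0$, and let
$Z\subset S^n$ be the compact set where $R(f,\cdot)=g$.

On $Z$ we have $\langle\nabla_fR,f\rangle=2R>0$. Hence the convex cone generated
by the vectors $\nabla_fR(f,x)$, $x\in Z$, is closed. Suppose that it does not
contain $f-f_0$. Then there is a vector $w$ with $\langle f-f_0,w\rangle<0$ and
$\langle\nabla_fR,w\rangle\geq0$ on $Z$. Adding a small positive multiple of $f$
to $w$ makes the second inequality strict. For small $t>0$, the form $f+tw$ then
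lies in our subset and is closer to $f_0$, which is a contradiction.

So $f-f_0$ is a linear combination of linearly independent vectors
$\nabla_fR(f,x_i)$ with $x_i\in Z$. Each $x_i$ minimizes $R(f,\cdot)-g$ on the
sphere, which gives the remaining equations.
\end{proof}

\begin{lem}\label{lem:generic}
For almost all $(f_0,g)$, the Jacobian matrix of \eqref{eq:system} is invertible
at every independent solution.
\end{lem}
\begin{proof}
The coordinates of $\nabla_fR(f,x)$ are polynomials of degree $2d-2$ in $x$. At
an independent solution there are therefore polynomials $h_1,\dots,h_k$ of this
degree such that $h_i(x_i)=1$ and $h_i(x_j)=0$ for $j\neq i$. The products of
$h_i^2$ with affine functions have degree less than $4d$, and their sums realize
arbitrary values and gradients at $x_1,\dots,x_k$.

It follows that varying $g$ and $f_0$ moves the last three groups of equations
in arbitrary directions, without affecting the first. The first group is a
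submersion in the $x_i$. So the system is a submersion in the unknowns and the
parameters together, and the parametric form of Sard's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Choose $(f_0,g)$ as in Lemma \ref{lem:generic}, for all $k$ at once. Independent
solutions are then isolated among the complex solutions. We use the
bihomogeneous B\'ezout inequality \cite{MS}: a system of $a+b$ equations on
$\bC^a\times\bC^b$, of bidegrees at most $(d_j,d'_j)$, has no more isolated
solutions than the coefficient of $\xi^a\zeta^b$ in
$\prod_j(d_j\xi+d'_j\zeta)$.

Take $(f,\lambda,\mu)$ as the first group of $N+2k$ variables, and the $x_i$ as
the second group of $(n+1)k$ variables. There are $k$ equations of bidegree
$(0,2)$, and the others have bidegree at most $(2,4d)$. The number of
independent solutions is thus at most
\[ 2^k\binom{N+(n+2)k}{nk}2^{N+2k}(4d)^{nk}\leq4^Nb^k,
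\qquad b=2^{3n+5}d^n . \]

The points $x_i$ of an independent solution are distinct. Permuting the indices
gives $k!$ different independent solutions with the same $f$. By Lemma
\ref{lem:extremal}, and since $b\geq N$, the number of components is at most
\[ 4^N\sum_{k=0}^N\frac{b^k}{k!}
\leq4^N\Bigl(\frac bN\Bigr)^N\sum_{k=0}^N\frac{N^k}{k!}
\leq\Bigl(\frac{4eb}{N}\Bigr)^N . \]
Finally, $N\geq d^n/n!$ and $4e<2^4$.
\end{proof}

\appendix

\section{Extending primitive triangulations}\label{app:extend}

The operations used here (placing, pulling, and cutting by a totally unimodular
system of hyperplanes) are standard; see \cite{HPPS}. We use repeatedly the fact
that a cone over a unimodular simplex is unimodular if some integral affine
function is $0$ on the base and $1$ at the apex. The notation $P\subset
O\subset\Delta^n_3$ is that of Section \ref{sec:config}.

\begin{lem}\label{lem:extend}
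There is a subdivision of $\Delta^n_3$, having $P$ as a cell, in which every
cell is a join $\tau*Q$. Here $Q$ is a face of $P$, $\tau$ is a lattice simplex
with vertices outside $P$, and either may be empty. The join $\tau*\sigma$ is
unimodular for every simplex $\sigma$ spanned by vertices of $Q$.
\end{lem}
\begin{proof}
We first subdivide $O$. Starting from $P$, add the remaining vertices of $O$ one
at a time. Each lies outside the convex hull of the previous ones. Cone it over
the boundary cells visible from it, or over all cells if it is not in their
affine span. The resulting cells have the required form. The joins $\tau*\sigma$
are unimodular because this holds for all simplices spanned by vertices of $O$.

Next we exhibit $O$ as a cell of a subdivision of $\Delta^n_3$. List the
coordinates \eqref{eq:gaps} chain by chain, and let
$y_i=p_0+\dots+p_{i-1}$. On $O$, each $y_i$ is either a constant integer or is
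equal to $r-z_a$, where $a$ belongs to the $r$th chain. Let $\mathcal D$ consist
of the functions $y_i-y_0$, the functions $y_{i+1}-y_i$, and the differences
$y_i-y_j$ which correspond to comparable pairs of elements of $\Pi$. Cut
$\Delta^n_3$ by all hyperplanes on which a member of $\mathcal D$ is an integer.

A system of differences of coordinates is totally unimodular, so the cells are
lattice polytopes. The polytope $O$ is defined by integer bounds on members of
$\mathcal D$, and on $O$ each member of $\mathcal D$ stays between two
consecutive integers. So $O$ is a cell. If $C'$ is a facet of any cell $C$, then
$C'$ is cut out by an extreme value of some member of $\mathcal D$. This gives
an integral affine function which is $0$ on $C'$ and $1$ at all the other
vertices of $C$.

Now order the lattice points outside $O$. Treat the cells not contained in $O$
in order of increasing dimension. Subdivide such a cell by coning, from its
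first vertex outside $O$, over the already subdivided facets which do not
contain that vertex. These subdivisions agree on common faces. By the previous
paragraph, each step preserves the stated form of the cells and their
unimodularity.
\end{proof}

The second lemma is the construction by parallel slices which is customary in
patchworking.

\begin{lem}\label{lem:layers}
For $1\leq j\leq d$, every primitive triangulation of
$\Delta^n_j=\{p_0\geq d-j\}$ extends to a primitive triangulation of
$\Delta^n_d$.
\end{lem}
\begin{proof}
By induction, we may assume that $j=d-1$. The region $0\leq p_0\leq1$ is
projectively equivalent to a prism. Its top is the simplex with vertices
$e_0+(d-1)e_i$, and its bottom is the simplex with vertices $de_i$, where
$1\leq i\leq n$. Cut it into $n$ simplices, the $i$th being the join of the top
face with indices $1,\dots,i$ and the bottom face with indices $i,\dots,n$.

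The top is already triangulated. Triangulate the bottom by alcoves, and each of
the $n$ simplices as a join. The integer vectors parallel to the two faces of
such a join form complementary summands of the lattice of horizontal vectors,
and the heights of the faces differ by $1$. So all the simplices are unimodular.
\end{proof}

\section{Small complexes with prescribed torsion}\label{app:torsion}

Building torsion from a binary expansion is a familiar device; see Newman
\cite{newman} for sharp results on complexes of fixed dimension. We need two
versions adapted to our purposes.

\begin{lem}\label{lem:telescope}
There is a constant $c\geq10$ with the following property. For all $r\geq1$ and
$1\leq q<2^r$, there are connected simplicial complexes
\[ Y_0\supset D_1\subset Y_1\supset\dots\supset D_{r+1}\subset Y_{r+1}, \]
with vertices in $\{1,\dots,c\}$, such that the difference of the inclusions
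$\bigoplus H_1(D_j)\to\bigoplus H_1(Y_j)$ has cokernel $\bZ/q$.
\end{lem}
\begin{proof}
Let $D_j$ be a wedge of two triangular loops $a$ and $b$. Its vertices are
$1,\dots,5$ if $j$ is odd, and $6,\dots,10$ if $j$ is even. Write
$q=\sum_{j=1}^rq_j2^{r-j}$ with $q_j\in\{0,1\}$.

For $1\leq j\leq r$, form $Y_j$ by joining the base points of $D_j$ and
$D_{j+1}$ by an edge and attaching two discs. The discs identify the loops $a$
and $b$ of $D_j$ with the loops $ab^{q_j}$ and $b^2$ of $D_{j+1}$. Triangulate
them, using new interior vertices, so as to obtain a simplicial complex. Only
four different complexes are needed, so the number of vertices is bounded. Let
$Y_0$ and $Y_{r+1}$ be obtained from $D_1$ and $D_{r+1}$ by filling in the
triangle $a$.

The cokernel is generated by the classes $a$ and $b$ of $D_{r+1}$. The two ends
impose the relations $a+qb=0$ and $a=0$.
\end{proof}

\begin{lem}\label{lem:cube}
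Let $u\geq c+2$ and $r=2^{u-c}-2$. For every $1\leq q<2^r$, there is a
simplicial complex $K$ on at most $2u$ vertices such that the torsion subgroup
of $\tH_{u-4}(K)$ is $\bZ/q$.
\end{lem}
\begin{proof}
With the complexes of Lemma \ref{lem:telescope}, form the space
\[ Y=\bigcup_jY_j\times\{j\}\ \cup\ \bigcup_jD_j\times[j-1,j]. \]
By the Mayer--Vietoris sequence, $H_1(Y)=\bZ/q$.

Radial projection identifies a simplicial complex on $\{1,\dots,c\}$ with a
cubical subcomplex of the boundary of $[0,1]^c$. This subcomplex consists of the
points whose largest coordinate is $1$ and whose support is a simplex. A
Hamiltonian path identifies $[0,r+1]$ with a subcomplex of $[0,1]^{u-c}$. Hence
$Y$ is a subcomplex of the boundary of $[0,1]^u$, which is a sphere of dimension
$u-1$.

The proper faces of $[0,1]^u$ which are not in $Y$ correspond to the simplices of
a subcomplex $K$ of the boundary of the dual cross-polytope. It has at most $2u$
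vertices. In the barycentric subdivision, $Y$ and $K$ are full subcomplexes on
complementary sets of vertices, so $K$ is a deformation retract of the
complement of $Y$. Alexander duality gives $\tH_{u-4}(K)\cong H^2(Y)$, whose
torsion subgroup is $\bZ/q$.
\end{proof}

\end{document}
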